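\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Conf}{\mathrm{Conf}}

\begin{document}

\title[DPP on Riemann surfaces]{Number rigidity of Bergman determinantal point processes and the type of a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the determinantal point process induced by the Bergman kernel of any hyperbolic Riemann surface is equivalent to its reduced Palm measures, and hence is not number rigid. No bounded holomorphic function is required, so a question of Bufetov, Fan and Qiu has a negative answer. On a plane domain the process is number rigid only if it is empty. On a normal covering of a compact surface it is number rigid if and only if Brownian motion is recurrent. The proof rests on an exact entropy formula that comes from Abel's theorem. We also show that every weighted Bergman kernel on the whole plane gives a number rigid process, and we settle a question of Ghosh and Krishnapur on radial kernels.
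\end{abstract}

\maketitle

\section{Introduction}
This paper asks which property of a plane domain, or of a Riemann surface, decides whether the determinantal point process of its Bergman kernel is {\it number rigid}.

\subsection{Determinantal point processes}
Let $M$ be a locally compact Polish space with a Radon measure $\mu$, and let $\Conf(M)$ be the space of locally finite configurations on $M$, with the vague topology. If $K$ is the kernel of a locally trace class orthogonal projection of $L^2(M,\mu)$, there is a unique probability measure $\PP_K$ on $\Conf(M)$ with correlation measures
\[
\det\big[K(x_i,x_j)\big]_{i,j=1}^n\,d\mu(x_1)\cdots d\mu(x_n),\qquad n\ge1.
\]
It is the determinantal point process induced by $K$; see \cite{ST,So}. If $K(b,b)>0$, we write $\PP_K^b$ for the process induced by
\[
K^b(x,y)=K(x,y)-\frac{K(x,b)K(b,y)}{K(b,b)}.
\]
By a theorem of Shirai and Takahashi \cite{ST}, these are the reduced Palm measures of $\PP_K$: for every Borel function $f\ge0$,
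\begin{equation}\label{campbell}
\E_{\PP_K}\sum_{x\in X}f(x,X\setminus\{x\})=\int_M\E_{\PP_K^x}\big[f(x,X)\big]K(x,x)\,d\mu(x).
\end{equation}

A point process is number rigid if, for each relatively compact Borel set $B$, the number $\#B$ of points in $B$ coincides almost surely with a measurable function of the configuration in $M\setminus B$. This holds for the sine process (Ghosh \cite{G}), for the Ginibre process (Ghosh and Peres \cite{GP}), and for the Airy, Bessel and Gamma processes (Bufetov \cite{B}). Bufetov and Qiu \cite{BQ} proved it for the Bergman kernels on $\C$ with weights $e^{-2\psi}$, where $\Delta\psi$ lies between two positive constants. Ghosh and Krishnapur \cite{GK} proved it for radial measures on $\C$ under conditions on the moments, and asked whether unbounded support is enough.

The Bergman process of the unit disc $\D$ behaves differently. Using its description as the zero set of a Gaussian power series \cite{PV}, Holroyd and Soo \cite{HS} showed that it is not number rigid. Bufetov, Fan and Qiu \cite{BFQ} extended this to the weighted Bergman kernels of every domain that carries a non-constant bounded holomorphic function. Their theorem led Qiu and Wang \cite{QW} to construct number rigid processes on $\D$ from proper subspaces of the Bergman space. For the full Bergman space, the converse was left as a question in \cite[Section 1.3]{BFQ}: {\it if a domain has the Liouville property, that is, all its bounded holomorphic functions are constant, must the process be number rigid?}

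The method of \cite{BFQ} multiplies by bounded holomorphic functions, so it gives nothing on such a domain. Lower bounds for variances, as in \cite{BDQ,LR}, exclude only linear reconstruction of $\#B$. We show below that the answer is no, and that a Green function is already enough to exclude every reconstruction.

\subsection{Statements of main results}
From now on $M$ is a connected Riemann surface. To a $(1,0)$-form $\alpha=f\,dz$ we attach the measure $|\alpha|^2=|f|^2dA$, where $dA$ is Lebesgue measure in the coordinate $z$. Let $L^2(M)$ be the Hilbert space of such forms with $\|\alpha\|^2=\int_M|\alpha|^2<\infty$. The Bergman space $A^2(M)$ is its subspace of holomorphic forms. For a plane domain this is the usual Bergman space.

Choose a smooth area form $m$ and a Borel $(1,0)$-form $\eta$ with $|\eta|^2=m$. After division by $\eta$, forms become functions in $L^2(M,m)$, and $A^2(M)$ has a reproducing kernel $K_M$. The {\it Bergman process} $\PP_M=\PP_{K_M}$ does not depend on these choices. Neither do its Palm measures $\PP_M^b$, nor the probability measures
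\[
d\nu_M^b(x)=\frac{|K_M(x,b)|^2}{K_M(b,b)}\,dm(x).
\]

The surface $M$ is {\it hyperbolic} if it has a Green function $G_M$, or equivalently if Brownian motion on $M$ is transient. We normalize by $G_M(b,z)=-\log|z|+O(1)$ in a coordinate centred at $b$. On such a surface $K_M(b,b)>0$ for all $b$. Indeed, in a local coordinate, $\pi K_M(b,b)$ is at least the square of the logarithmic capacity at $b$ \cite{GZ}.

For probability measures $\PP,\mathbb{Q}$, let
\[
J(\PP,\mathbb{Q})=\int\log\frac{d\PP}{d\mathbb{Q}}\,d\PP+\int\log\frac{d\mathbb{Q}}{d\PP}\,d\mathbb{Q}
\]
be the symmetrized relative entropy. It is $+\infty$ unless the two measures are equivalent, that is, mutually absolutely continuous.

\begin{theorem}\label{thm-main}
Let $M$ be a hyperbolic Riemann surface. Then for every $b\in M$,
\begin{equation}\label{main-bound}
J(\PP_M,\PP_M^b)\le 2+4\int_M G_M(b,x)\,d\nu_M^b(x)<\infty .
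\end{equation}
For every relatively compact Borel set $B\subset M$, the conditional law of the configuration in $B$, given the configuration outside $B$, is almost surely equivalent to the law of the Poisson process with intensity $m|_B$. In particular, $\PP_M$ is not number rigid.
\end{theorem}

Nothing is assumed about the topology, the geometry or the boundary of $M$. For plane domains the theorem gives a complete answer.

\begin{corollary}\label{cor-plane}
The Bergman process of a domain $U\subset\C$ is number rigid if and only if $A^2(U)=\{0\}$. In particular, the complement of the middle-thirds Cantor set has the Liouville property, and its Bergman process is not number rigid.
\end{corollary}

The answer is also complete for periodic surfaces, and there both alternatives occur non-trivially.

\begin{theorem}\label{thm-cover}
Let $M$ be an unramified normal covering of a compact Riemann surface, with deck group $\Gamma$. The following are equivalent:
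\begin{enumerate}
\item $\PP_M$ is number rigid;
\item Brownian motion on $M$ is recurrent;
\item $\Gamma$ has a subgroup of finite index isomorphic to $\Z^d$ with $d\in\{0,1,2\}$.
\end{enumerate}
\end{theorem}

Thus on $\Z^d$-coverings, which all have the Liouville property \cite{LS}, number rigidity holds exactly when $d\le2$. It fails, for example, on the triply periodic minimal surface of Schwarz. Non-rigidity in dimensions $d\ge3$ was proved for lattices with large Gaussian perturbations by Peres and Sly \cite{PS}, and for Coulomb gases by Thoma \cite{T}. We do not know whether (2) implies (1) on an arbitrary Riemann surface.

The question of \cite{BFQ} allows weights. It has a positive answer, with no growth or smoothness condition on the weight, when the complement of the domain is countable.

\begin{theorem}\label{thm-weight}
The following projections induce number rigid processes.
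\begin{enumerate}
\item The projection of $L^2(U,w\,dA)$ onto its holomorphic functions, where $U\subset\C$ is a domain with countable (possibly empty) complement, and $w:U\to(0,\infty)$ is Borel and locally bounded away from zero.
\item The projection of $L^2(\C,\mu)$ onto the closure of the polynomials, where $\mu$ is a radial probability measure with finite moments and unbounded support.
\end{enumerate}
\end{theorem}

Part (2) answers the question of Ghosh and Krishnapur.

The idea behind Theorem \ref{thm-main} is as follows. On a compact surface of genus $g$, a sample $Y$ of a Palm measure has $g-1$ points. They are half of the zeros of a holomorphic form, and by Abel's theorem the other half has the same law as $Y$. This symmetry makes the entropy between two Palm measures exactly computable. We reach open surfaces by sewing a disc to the boundary along many short arcs.

The geometry used in the first step is classical. Related expressions of Green functions as integrals over the theta divisor occur in Arakelov theory; see Bost \cite{Bo}, de Jong \cite{dJ} and Wilms \cite{W}. The second step imitates the wired boundary condition for spanning forests \cite{BLPS}.

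\section{Rigidity of DPP with Bergman kernels}
In this section we prove the results stated above, assuming one key lemma. We write $S_\phi(X)=\sum_{x\in X}\phi(x)$. If $K$ is a projection kernel and $\phi$ is bounded with compact support, then
\begin{equation}\label{var}
\Var S_\phi=\mathcal{E}(\phi):=\frac12\iint|\phi(x)-\phi(y)|^2|K(x,y)|^2\,d\mu(x)\,d\mu(y).
\end{equation}
We use the notation $\mathcal{E}(\phi)$ for all Borel functions $\phi$.

\begin{proposition}[Ghosh and Peres \cite{GP}]\label{prop-GP}
Suppose that for each compact set $B$ there are bounded, compactly supported Borel functions $\phi$, equal to $1$ on $B$, for which $\Var S_\phi$ is arbitrarily small. Then the process is number rigid.
\end{proposition}

Two standard lemmas let us pass to limits. In both, all kernels are written with the same $m$ and $\eta$ on their common domain.

\begin{lemma}\label{lem-lsc}
Let $K,L$ be locally bounded projection kernels on a surface $M$, and let $K_n,L_n$ be such kernels on surfaces $M_n$. Suppose that every open $W\Subset M$ lies in $M_n$ for large $n$, and that $K_n\to K$ and $L_n\to L$ uniformly on $W\times W$. Then
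\[
J(\PP_K,\PP_L)\le\liminf_{n\to\infty} J(\PP_{K_n},\PP_{L_n}).
\]
\end{lemma}

\begin{proof}
The Laplace functionals of the processes restricted to $W$ are Fredholm series, which converge by Hadamard's inequality and dominated convergence. Hence the restricted processes converge weakly. Relative entropy is jointly lower semicontinuous under weak convergence, and it decreases under restriction. So the inequality holds with $\PP_K,\PP_L$ replaced by their restrictions to $W$. Relative entropy is also continuous along increasing sequences of $\sigma$-algebras, so we may let $W\uparrow M$.
\end{proof}

The next lemma is a form of Ramadanov's theorem \cite{R}.

\begin{lemma}\label{lem-ram}
Let $U_j\uparrow M$ be open sets. Let $w_j:U_j\to(0,\infty)$ be Borel weights, locally bounded away from zero, that increase to a weight $w$ on $M$. Let $H$ be the Hilbert space of holomorphic forms on $M$ with $\int w|\alpha|^2<\infty$. Let $H_j$ be a closed subspace of the corresponding space for $(U_j,w_j)$, with norm $\|\cdot\|_j$, and assume that restriction maps $H$ and $H_{j+1}$ into $H_j$. Then the reproducing kernels satisfy $\|K_j(\cdot,y)-K(\cdot,y)\|_j\to0$ for every $y$, and $K_j\to K$ locally uniformly.
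\end{lemma}

\begin{proof}
Put $k_j=K_j(\cdot,y)$ and $k_\infty=K(\cdot,y)$. For $j<l\le\infty$,
\begin{equation}\label{ram}
\|k_l-k_j\|_j^2=\|k_l\|_j^2-2k_l(y)+k_j(y)\le k_j(y)-k_l(y).
\end{equation}
So $k_j(y)$ decreases to some $c\ge k_\infty(y)$, and $k_j$ converges locally uniformly to a holomorphic form $k$ with $k(y)=c$. By Fatou's lemma, $k\in H$ and $\|k\|^2\le c$. Hence $c^2=|k(y)|^2\le c\,k_\infty(y)$, which gives $c=k_\infty(y)$. The first assertion is now \eqref{ram} with $l=\infty$, and the second follows from Montel's theorem.
\end{proof}

Call $\Omega$ a {\it regular domain} if it is a relatively compact connected open subset of a non-compact Riemann surface, and is the interior of a compact surface with real-analytic boundary. Every non-compact Riemann surface is an increasing union of regular domains \cite{AS}. Here is the main estimate of the paper.

\begin{lemma}\label{lem-key}
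For every regular domain $\Omega$ and every $b\in\Omega$,
\[
J(\PP_\Omega,\PP_\Omega^b)\le2+4\int_\Omega G_\Omega(b,x)\,d\nu_\Omega^b(x).
\]
\end{lemma}

Its proof occupies Section \ref{sec-key}.

\subsection{Non-rigid kernels via the Green function}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take regular domains $\Omega_j\uparrow M$ containing $b$. By Lemma \ref{lem-ram}, $K_{\Omega_j}\to K_M$ locally uniformly, and $\nu^b_{\Omega_j}\to\nu_M^b$ in total variation, with uniform convergence of the densities near $b$. The function $G_M(b,\cdot)$ is integrable near $b$ and bounded outside each neighbourhood of $b$. Since $G_{\Omega_j}\le G_M$, we get
\[
\limsup_{j\to\infty}\int G_{\Omega_j}(b,\cdot)\,d\nu_{\Omega_j}^b\le\int G_M(b,\cdot)\,d\nu_M^b<\infty .
\]
Now \eqref{main-bound} follows from Lemmas \ref{lem-key} and \ref{lem-lsc}. In particular, $\PP_M^b$ is equivalent to $\PP_M$ for all $b$.

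We claim that for $k\ge1$ and every Borel function $f\ge0$ on $M^k\times\Conf(M)$,
\begin{equation}\label{null}
\E_{\PP_M}\sum_{\mathbf{x}}f(\mathbf{x},X\setminus\mathbf{x})=0
\quad\Longleftrightarrow\quad
\int_{M^k}\E_{\PP_M}f(\mathbf{x},X)\,dm^{\otimes k}(\mathbf{x})=0,
\end{equation}
where the sum is over $k$-tuples of distinct points of $X$. For $k=1$ this follows from \eqref{campbell} and the equivalence just proved. For $k>1$, apply the case $k=1$ to
\[
f_1(x,X)=\sum_{\mathbf{y}}f\big((x,\mathbf{y}),X\setminus\mathbf{y}\big),
\]
where $\mathbf{y}$ runs over $(k-1)$-tuples of distinct points of $X$, and then use the induction hypothesis for each fixed $x$.

Given an event $\mathcal{A}$, let $f$ be the indicator of the set where $\mathbf{x}\in B^k$, $X\cap B=\emptyset$ and $X\cup\mathbf{x}\in\mathcal{A}$. The expectation on the left of \eqref{null} is then $k!\,\PP_M(\mathcal{A}\cap\{\#B=k\})$. Letting $k$ vary (the case $k=0$ is trivial), we see that the law of $(X\cap B,X\setminus B)$ is equivalent to the product of the Poisson law on $B$ and the finite measure $\PP_M(\,\cdot\cap\{\#B=0\})$. So the conditional law of $X\cap B$ is almost surely equivalent to the Poisson law. If $m(B)>0$, every value of $\#B$ has positive conditional probability, and $\PP_M$ is not number rigid.
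\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-plane}]
If $\C\setminus U$ has logarithmic capacity zero, then $A^2(U)=\{0\}$ by Carleson's theorem \cite[Chapter VI]{C}, and the process is empty. Otherwise $U$ is hyperbolic and Theorem \ref{thm-main} applies. The Cantor set has positive Hausdorff dimension, hence positive capacity. It has length zero, so it is removable for bounded holomorphic functions by Painlev\'e's theorem.
\end{proof}

\subsection{Rigid kernels via the Floquet transform}

\begin{proof}[Proof of Theorem \ref{thm-cover}]
The equivalence of (2) and (3) is a theorem of Varopoulos \cite[Chapter X]{VSC}, and Theorem \ref{thm-main} shows that (1) implies (2). Assume (3). If $M$ is compact, the total number of points is deterministic and (1) is clear. After passing to a subgroup, we may therefore assume that $\Gamma=\Z^d$ with $d\in\{1,2\}$.

Fix an invariant conformal metric with area form $m$, a relatively compact Borel fundamental domain $D$, and a smooth map $\xi:M\to\R^d$ with $\xi(nx)=\xi(x)+n$. Constants $C$ depend only on these data. For $\theta\in\T^d=\R^d/\Z^d$, let $|\theta|$ be its distance to $0$. We say that a form or function $\alpha$ has character $\theta$ if $n^*\alpha=e^{2\pi in\cdot\theta}\alpha$ for all $n$.

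Let $P_\theta$ be the projection of $L^2(D)$ onto the restrictions of the holomorphic forms with character $\theta$. These forms are the sections of a line bundle of fixed degree on $M/\Gamma$, so $\operatorname{rank}P_\theta\le C$. The Floquet transform
\[
\alpha\longmapsto\alpha_\theta=\sum_{n\in\Z^d}e^{-2\pi in\cdot\theta}n^*\alpha
\]
is unitary from $L^2(M)$ onto $L^2(\T^d;L^2(D))$, and $\alpha$ is holomorphic if and only if almost every $\alpha_\theta$ is. So it turns the Bergman projection into multiplication by $P_\theta$. The numbers $t_n=\int_D\int_{nD}|K_M|^2\,dm\,dm$ are therefore the squared Hilbert--Schmidt norms of the Fourier coefficients of $\theta\mapsto P_\theta$. For a finite sum $\phi=\sum c_n\mathbf{1}_{nD}$, formula \eqref{var} and Parseval's identity give
\begin{equation}\label{floquet}
\Var S_\phi=\int_{\T^d}|\hat c(q)|^2s(q)\,dq,
\end{equation}
where $\hat c(q)=\sum c_ne^{2\pi in\cdot q}$ and
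\[
s(q)=\sum_nt_n\big(1-\cos(2\pi n\cdot q)\big)=\frac12\int_{\T^d}\|P_{\theta+q}-P_\theta\|_{HS}^2\,d\theta .
\]

Let $q\in[-\frac12,\frac12]^d$ and $\theta'=\theta+q\ne0$. We claim that
\begin{equation}\label{angle}
\|(1-P_{\theta'})P_\theta\|\le C|q|/|\theta'|.
\end{equation}
In the proof of this claim all norms are $L^2$ norms on $D$. Let $\alpha$ be holomorphic with character $\theta$ and norm $1$. The form $\beta=e^{2\pi iq\cdot\xi}\alpha$ has character $\theta'$, and $\|\beta-\alpha\|+\|d\beta\|\le C|q|$. By the Hodge decomposition for a flat unitary line bundle on $M/\Gamma$, we have $(1-P_{\theta'})\beta=\partial u$ for a smooth function $u$ with character $\theta'$. Stokes' formula on $M/\Gamma$ gives
\[
\|\nabla u\|^2=4\|\partial u\|^2\quad\text{and}\quad\|\partial u\|^2=\langle\beta,\partial u\rangle\le C|q|\,\|u\|.
\]
Let $e_j$ be the standard generators of $\Z^d$. Poincar\'e's inequality on a regular domain containing $D$ and all $e_jD$ gives
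\[
|e^{2\pi i\theta'_j}-1|\,\|u\|=\|e_j^*u-u\|\le C\|\nabla u\|.
\]
Hence $|\theta'|\,\|u\|\le C\|\partial u\|$. It follows that $\|\partial u\|\le C|q|/|\theta'|$, which proves \eqref{angle}.

For any two projections, $\|P-P'\|_{HS}^2=\|(1-P')P\|_{HS}^2+\|(1-P)P'\|_{HS}^2$. Since the ranks are bounded and $d\le2$, \eqref{angle} yields
\[
s(q)\le C\int_{\T^d}\min\Big(1,\frac{|q|^2}{|\theta|^2}\Big)d\theta\le s_0(q):=C'|q|^d\log\frac2{|q|}.
\]
The function $1/s_0$ is not integrable, so $I_\epsilon=\int_{\T^d}(s_0+\epsilon)^{-1}dq\to\infty$ as $\epsilon\to0$. Define $c\in\ell^2(\Z^d)$ by $\hat c=I_\epsilon^{-1}(s_0+\epsilon)^{-1}$. Then the integral in \eqref{floquet} is at most $1/I_\epsilon$. The probability measure $\hat c\,dq$ tends to the point mass at $0$, so $c_n\to1$ for each $n$.

As $s$ is bounded, the integral in \eqref{floquet} is a bounded quadratic form on $\ell^2(\Z^d)$. We can thus reset $c_n$ to $1$ on a given finite set and truncate $c$, while keeping the integral arbitrarily small. Proposition \ref{prop-GP} gives (1).
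\end{proof}

\subsection{Rigid kernels via polynomial ensembles}
Let $\mathcal{P}_n$ be the space of polynomials of degree less than $n$. The next lemma combines two known ideas: the averaging property of conditional kernels, due to Bufetov, Qiu and Shamov \cite{BQS}, and a finite rank bound for variances of the kind used on the real line by Breuer and Duits \cite{BD}.

\begin{lemma}\label{lem-poly}
Let $\mu$ be a measure on $\C$ such that $\mathcal{P}_n$ embeds in $L^2(\mu)$, and let $K$ be the kernel of the projection onto $\mathcal{P}_n$. Then for all $e\in\C$ and $r>0$,
\begin{equation}\label{universal}
\iint\frac{r^2|x-y|^2}{(|x-e|+3r)^2(|y-e|+3r)^2}\,|K(x,y)|^2\,d\mu(x)\,d\mu(y)\le6 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $p\in\C$. Put $A=\{x:|x-p|\ge r\}$ and $\phi(x)=r/(x-p)$, so that $|\phi|\le1$ on $A$. We first show that
\begin{equation}\label{outside}
\iint_{A\times A}|\phi(x)-\phi(y)|^2|K(x,y)|^2\,d\mu(x)\,d\mu(y)\le2 .
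\end{equation}
Let $\Psi$ be the Vandermonde determinant in $n$ variables, normalized in $L^2(\mu^{\otimes n})$. Then
\begin{equation}\label{slater}
K(x,y)=n\int\Psi(x,\mathbf{t})\overline{\Psi(y,\mathbf{t})}\,d\mu^{\otimes(n-1)}(\mathbf{t}).
\end{equation}
For $\mathbf{z}\in(\C\setminus A)^k$, let $N(\mathbf{z})$ be the squared norm of $\Psi(\cdot,\mathbf{z})$ on $A^{n-k}$. If $N(\mathbf{z})>0$, this function is a multiple of the determinant of an orthonormal basis of
\[
H_{\mathbf{z}}=\prod_{i=1}^k(x-z_i)\cdot\mathcal{P}_{n-k}\subset L^2(A,\mu).
\]
Let $K_{\mathbf{z}}$ be the projection onto $H_{\mathbf{z}}$. Split \eqref{slater} according to which variables lie outside $A$, and use the analogous formula for $K_{\mathbf{z}}$. For $x,y\in A$ this gives
\[
K(x,y)=\sum_{k=0}^n\binom nk\int_{(\C\setminus A)^k}K_{\mathbf{z}}(x,y)\,N(\mathbf{z})\,d\mu^{\otimes k}(\mathbf{z}).
\]
The weights have total mass $\|\Psi\|^2=1$. By Jensen's inequality, it is enough to prove \eqref{outside} for each $Q=K_{\mathbf{z}}$.

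For $Q$, the left side of \eqref{outside} equals $2\|\phi Q\|_{HS}^2-2\|Q\phi Q\|_{HS}^2=2\|(1-Q)\phi Q\|_{HS}^2$. If the factor in $\mathcal{P}_{n-k}$ of an element of $H_{\mathbf{z}}$ vanishes at $p$, then multiplication by $\phi$ keeps that element in $H_{\mathbf{z}}$. So $(1-Q)\phi Q$ has rank at most $1$ and norm at most $1$. This proves \eqref{outside}.

Apply \eqref{outside} to three equally spaced points $p$ on the circle $|p-e|=3r$. The three excluded discs are disjoint, so every pair $x,y$ avoids one of them. For that disc,
\[
|\phi(x)-\phi(y)|\ge\frac{r|x-y|}{(|x-e|+3r)(|y-e|+3r)}.
\]
Adding the three inequalities gives \eqref{universal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-weight}]
We first check that the kernel $K$ of the projection satisfies \eqref{universal}. In case (2) put $U=\C$. Here $K(x,y)=\sum_j(x\bar y)^j/\|z^j\|^2$, and the series converges locally uniformly because the support of $\mu$ is unbounded. So \eqref{universal} follows from Lemma \ref{lem-poly} and Fatou's lemma.

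In case (1) put $d\mu=w\,dA$. Take open sets $U_j\Subset U$ with $U_j\uparrow U$, and let $d\mu_j=\mathbf{1}_{U_j}\min(w,j)\,dA$. Let $H_j$ be the closure in $L^2(\mu_j)$ of the rational functions without poles in $U$. These functions form the union of an increasing sequence of spaces $q^{-1}\mathcal{P}_n$, where $q$ is a polynomial without zeros in $U$. Lemma \ref{lem-poly} for the measures $|q|^{-2}\mu_j$ and Fatou's lemma give \eqref{universal} for the kernel of $H_j$. By Runge's theorem, $H_j$ contains the restriction of every holomorphic function on $U$. So Lemma \ref{lem-ram} applies, and Fatou's lemma gives \eqref{universal} for $K$.

In both cases $E=(\C\cup\{\infty\})\setminus U$ is a countable compact subset of the sphere. The function $\psi(z)=\min(1,(|z|-1)_+)$ is Lipschitz for the chordal metric. By \eqref{universal}, the functions $\psi_{e,r}(z)=\psi((z-e)/r)$ therefore satisfy $\mathcal{E}(\psi_{e,r})\le C$ with an absolute constant.

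Fix a compact set $B\subset U$ and a finite point $e\in E$. As $r\to0$, the functions $\psi_{e,r}(x)-\psi_{e,r}(y)$ tend to $0$ pointwise on $U\times U$ and stay bounded in $L^2(|K|^2\mu\otimes\mu)$. Hence they tend to $0$ weakly. By Mazur's lemma, there are finite convex combinations $\chi_e$ of the $\psi_{e,r}$ that equal $1$ on $B$, vanish near $e$, and have $\mathcal{E}(\chi_e)$ as small as we wish. For $e=\infty$, the same argument applies to $1-\psi_{0,r}$ as $r\to\infty$.

Given $\epsilon>0$, choose these functions with $\sum_{e\in E}\mathcal{E}(\chi_e)<\epsilon$. By compactness, the minimum $\phi$ of finitely many of them vanishes near $E$. Then $\phi$ has compact support in $U$, equals $1$ on $B$, and satisfies $\mathcal{E}(\phi)\le\sum_e\mathcal{E}(\chi_e)<\epsilon$. Proposition \ref{prop-GP} finishes the proof.
\end{proof}

\section{Proof of Lemma \ref{lem-key}}\label{sec-key}
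We first compute the entropy between two Palm measures on a compact surface. We then approximate the disjoint union of $\Omega$ and a disc by compact surfaces.

\subsection{An entropy formula on compact surfaces}
Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, and write $K=K_\Sigma$. We use the Riemann--Roch theorem and Abel's theorem as in \cite[Chapter 2]{GH}. The holomorphic forms have no common zero, so $K(b,b)>0$ for all $b$. For distinct $a,b\in\Sigma$, let $h$ be a real solution of
\begin{equation}\label{dipole}
\Delta h=2\pi(\delta_b-\delta_a).
\end{equation}
It is unique up to an additive constant. It behaves like $-\log|z|$ at $a$ and like $\log|z|$ at $b$.

\begin{theorem}\label{thm-compact}
With this notation,
\[
J(\PP_\Sigma^a,\PP_\Sigma^b)=4\int_\Sigma h\,d(\nu_\Sigma^a-\nu_\Sigma^b).
\]
\end{theorem}

\begin{proof}
The kernel $K^b$ projects onto the forms vanishing at $b$, a space of dimension $g-1$. So we may view $\PP^b_\Sigma$ as a measure on the complex manifold $\Sigma^{(g-1)}$ of effective divisors $Y=y_1+\cdots+y_{g-1}$. Take an orthonormal basis $\alpha_1,\dots,\alpha_g$ of $A^2(\Sigma)$ and put
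\[
F_Y(x)=\det\big[\alpha_i(y_j)\big]_{i,j=1}^g,\qquad y_g=x .
\]
This is a holomorphic form in $x$ that vanishes on $Y$, and $|F_Y|$ does not depend on the basis. Choose the basis so that $\alpha_1,\dots,\alpha_{g-1}$ vanish at $b$. Then $|\alpha_g(b)|^2=K(b,b)$, and on unordered tuples
\begin{equation}\label{density}
d\PP_\Sigma^b(Y)=\Big|\det\big[\alpha_i(y_j)\big]_{i,j=1}^{g-1}\Big|^2\prod_jdm(y_j)=\frac{|F_Y(b)|^2}{K(b,b)}\prod_jdm(y_j).
\end{equation}
The density vanishes only on a proper analytic subset. The same holds at $a$, so $\PP^a_\Sigma$ and $\PP^b_\Sigma$ are equivalent.

\smallskip
{\it The residual divisor has the same law.} Let $\mathcal{U}\subset\Sigma^{(g-1)}$ be the open set of those $Y$ for which the holomorphic forms with divisor at least $Y$ make up a line. By \eqref{density}, it has full measure. For $Y\in\mathcal{U}$, a non-zero form in this line has divisor $Y+Y'$, with $Y'$ effective of degree $g-1$. If $\mathcal{K}$ is a canonical divisor, the Riemann--Roch theorem gives
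\[
\dim H^0(\mathcal{K}-Y')=\dim H^0(Y)=\dim H^0(\mathcal{K}-Y)=1,
\]
so $Y'\in\mathcal{U}$. The line, and hence $Y'$, depends holomorphically on $Y$. Thus $\iota:Y\mapsto Y'$ is a holomorphic involution of $\mathcal{U}$.

Each $\alpha\in A^2(\Sigma)$ defines a holomorphic $1$-form $\tilde\alpha$ on $\Sigma^{(g-1)}$, the sum of its pull-backs by the coordinates $y_j$. This is the pull-back of a constant form on the Jacobian by the Abel--Jacobi map. All the divisors $Y+Y'$ are linearly equivalent, so by Abel's theorem the Abel--Jacobi images of $Y$ and $Y'$ have constant sum. Hence $\iota^*\tilde\alpha=-\tilde\alpha$.

The first equality in \eqref{density} says that
\[
\PP^b_\Sigma=|\tilde\alpha_1\wedge\cdots\wedge\tilde\alpha_{g-1}|^2 .
\]
Therefore $\iota$ preserves $\PP_\Sigma^b$. The map $\iota$ does not depend on $b$, so it preserves $\PP_\Sigma^a$ too.

\smallskip
{\it The likelihood ratio.} If $f$ is meromorphic on $\Sigma$, finite and non-zero at $a$ and $b$, then Green's formula and \eqref{dipole} give
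\[
\log|f(b)|-\log|f(a)|=\sum_{x\in\Sigma}\operatorname{ord}_x(f)\,h(x).
\]
Apply this to the quotient of $F_Y$ by a fixed holomorphic form that vanishes at neither $a$ nor $b$. By \eqref{density}, there is a constant $c$ such that, for almost every $Y$,
\begin{equation}\label{ratio}
\log\frac{d\PP_\Sigma^a}{d\PP_\Sigma^b}(Y)=c-2S_h(Y)-2S_h(Y').
\end{equation}
Put $d\kappa=K(x,x)\,dm(x)$. Under $\PP_\Sigma^a$, both $Y$ and $Y'$ have intensity $\kappa-\nu_\Sigma^a$. Under $\PP_\Sigma^b$, both have intensity $\kappa-\nu_\Sigma^b$. As $h\in L^1(\kappa)$, the function \eqref{ratio} is integrable under both laws. Its two expectations are
\[
c-4\int h\,d(\kappa-\nu_\Sigma^a)\quad\text{and}\quad c-4\int h\,d(\kappa-\nu_\Sigma^b),
\]
and $J(\PP_\Sigma^a,\PP_\Sigma^b)$ is the first minus the second.
\end{proof}

\subsection{Sewing the boundary}
Let $\Omega$ be a regular domain and let $V=\Omega\sqcup\D$. Each of the $k$ circles of $\partial V$ has a collar in $\overline V$ that is conformally equivalent to $\{0\le\operatorname{Im}\zeta<\delta\}/\Z$. We take the collars disjoint. Let $\lambda$ be the probability measure $|d\zeta|/k$ on $\partial V$.

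Let $n>\max(1,1/\delta)$ and $N=kn$. Cut each circle into $n$ equal arcs, and call all these arcs $I_1,\dots,I_N$. Cut each $I_i$ into $N$ equal arcs $I_{i1},\dots,I_{iN}$. Glue $I_{ij}$ to $I_{ji}$ by the map of the form $\zeta\mapsto c_{ij}-\zeta$; for $i=j$ this folds the arc at its midpoint. Outside a finite set, these maps define an involution $\sigma$ of $\partial V$ that preserves $\lambda$.

The quotient $\Sigma_n$ of $\overline V$ is a compact connected Riemann surface. Indeed, at an interior point of a glued edge, the charts $\zeta$ and $c_{ij}-\zeta$ on the two sides fit together. At each of the finitely many vertices, some half-discs are glued cyclically into a Euclidean cone, which is conformally a disc. The surface $V$ is an open subset of $\Sigma_n$ of full measure. So $L^2(\Sigma_n)=L^2(V)$, and
\[
A^2(\Sigma_n)\subset A^2(V)=A^2(\Omega)\oplus A^2(\D).
\]

Let $\mathcal{D}(u)=\int_V|\nabla u|^2$ be the Dirichlet integral. A function $u\in W^{1,2}(\Sigma_n)$ restricts to an element of $W^{1,2}(V)$ whose trace satisfies $u\circ\sigma=u$. The next lemma says that such a trace is nearly constant. From here on, constants $C$ do not depend on $n$.

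\begin{lemma}\label{lem-trace}
If $u\in W^{1,2}(\Sigma_n)$ and $\int u\,d\lambda=0$, then $\|u\|^2_{L^2(\lambda)}\le C\,\mathcal{D}(u)/n$.
\end{lemma}

\begin{proof}
All norms are taken in $L^2(\lambda)$. Let $\tilde u$ be equal on $I_i$ to the mean $u_i$ of $u$ over $I_i$. Then
\[
\langle\tilde u,\tilde u\circ\sigma\rangle=\frac1{N^2}\sum_{i,j}u_i\overline{u_j}=0 .
\]
Since $u\circ\sigma=u$, it follows that $\sqrt2\,\|\tilde u\|=\|\tilde u-\tilde u\circ\sigma\|\le2\|u-\tilde u\|$. Hence
\[
\|u\|^2=\|\tilde u\|^2+\|u-\tilde u\|^2\le3\|u-\tilde u\|^2.
\]
Let $Q_i$ be the square of side $1/n$ in the collar with base $I_i$. The trace and Poincar\'e inequalities on the unit square give, after scaling,
\[
\int_{I_i}|u-u_i|^2\,|d\zeta|\le\frac Cn\int_{Q_i}|\nabla u|^2 .
\]
The squares do not overlap, so summing over $i$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem-kernel}
The genus of $\Sigma_n$ tends to infinity. For each $y\in V$ we have $K_{\Sigma_n}(\cdot,y)\to K_V(\cdot,y)$ in $L^2(V)$, and $K_{\Sigma_n}\to K_V$ locally uniformly on $V\times V$.
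\end{lemma}

\begin{proof}
Let $\Pi_n$ be the projection onto $A^2(\Sigma_n)$, and let $\alpha\in A^2(V)$. By the Hodge decomposition, $\alpha-\Pi_n\alpha=\partial u_n$ for some $u_n\in W^{1,2}(\Sigma_n)$, which we normalize by $\int u_n\,d\lambda=0$. Stokes' formula on $\Sigma_n$ gives
\[
\mathcal{D}(u_n)=4\|\partial u_n\|^2\le4\|\alpha\|^2.
\]
By Lemma \ref{lem-trace}, the traces of $u_n$ tend to $0$ in $L^2(\lambda)$. So $(u_n)$ is bounded in $W^{1,2}(V)$, and every weak limit point $u$ lies in $W_0^{1,2}(V)$. As $\alpha$ is holomorphic on $V$, we have $\langle\alpha,\partial u\rangle=0$ for each such $u$. Therefore
\[
\|\alpha-\Pi_n\alpha\|^2=\langle\alpha,\partial u_n\rangle\longrightarrow0 .
\]
Since $A^2(V)$ has infinite dimension, the rank of $\Pi_n$, which is the genus, tends to infinity. The second assertion follows from $K_{\Sigma_n}(\cdot,y)=\Pi_nK_V(\cdot,y)$. The third then follows from Montel's theorem, because $K_{\Sigma_n}(x,x)\le K_V(x,x)$.
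\end{proof}

Now let $a$ be the centre of $\D$ and let $b\in\Omega$. Define $h$ on $V$ by
\[
h=G_\D(a,\cdot)\ \text{ on }\D,\qquad h=-G_\Omega(b,\cdot)\ \text{ on }\Omega .
\]
Let $h_n$ be the solution of \eqref{dipole} on $\Sigma_n$ with $\int h_n\,d\lambda=0$.

\begin{lemma}\label{lem-green}
The functions $v_n=h_n-h$ are uniformly bounded and tend to $0$ locally uniformly on $V$.
\end{lemma}

\begin{proof}
The function $h$ is smooth up to $\partial V$ and vanishes there, and it has the same poles as $h_n$. So $v_n$ is continuous on $\Sigma_n$, lies in $W^{1,2}(\Sigma_n)$, is harmonic in $V$, and has $\int v_n\,d\lambda=0$. Since $v_n$ is smooth near $a$ and $b$, we may test \eqref{dipole} against it:
\[
\int\nabla h_n\cdot\nabla v_n=2\pi\big(v_n(a)-v_n(b)\big).
\]
On the other hand, $\int\nabla h\cdot\nabla v_n=0$. Indeed, $v_n$ is harmonic in $V$, and $h$ is the sum of a compactly supported $W^{1,1}$ function and an element of $W_0^{1,2}(V)$.

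The harmonic measures of points in a compact subset of $V$ have uniformly bounded densities with respect to $\lambda$. With Lemma \ref{lem-trace}, this gives
\[
\mathcal{D}(v_n)=2\pi\big(v_n(a)-v_n(b)\big)\le C\|v_n\|_{L^2(\lambda)}\le C\big(\mathcal{D}(v_n)/n\big)^{1/2}.
\]
Thus $\mathcal{D}(v_n)\to0$ and $\|v_n\|_{L^2(\lambda)}\to0$, and so $v_n\to0$ locally uniformly.

In particular, the $h_n$ are uniformly bounded on the boundaries of two small discs around $a$ and $b$. By the maximum principle on $\Sigma_n$, they are uniformly bounded outside these discs. The function $h$ is bounded there too, and $v_n\to0$ uniformly on the discs. Hence the $v_n$ are uniformly bounded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-key}]
The kernel $K_V$ is the direct sum of $K_\Omega$ and $K_\D$. By Lemma \ref{lem-kernel}, $\nu_{\Sigma_n}^a\to\nu_\D^a$ and $\nu_{\Sigma_n}^b\to\nu_\Omega^b$ in total variation, and the densities converge uniformly near $a$ and $b$. The function $h$ is integrable near its poles and bounded away from them. Theorem \ref{thm-compact} and Lemma \ref{lem-green} therefore give
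\begin{align*}
\lim_{n\to\infty}J(\PP_{\Sigma_n}^a,\PP_{\Sigma_n}^b)
&=\lim_{n\to\infty}4\int(h+v_n)\,d(\nu^a_{\Sigma_n}-\nu^b_{\Sigma_n})\\
&=4\int_\D G_\D(a,\cdot)\,d\nu_\D^a+4\int_\Omega G_\Omega(b,\cdot)\,d\nu_\Omega^b .
\end{align*}
Since $\nu_\D^a$ is normalized area measure, the first term equals $4\int_0^1(-\log t)\,2t\,dt=2$.

Finally, $K_V(x,a)=0$ for $x\in\Omega$. So by Lemma \ref{lem-kernel}, locally uniformly on $\Omega\times\Omega$,
\[
K_{\Sigma_n}^a\longrightarrow K_\Omega\quad\text{and}\quad K_{\Sigma_n}^b\longrightarrow K_\Omega^b .
\]
Lemma \ref{lem-lsc}, with $M=\Omega$ and $M_n=\Sigma_n$, now yields
\[
J(\PP_\Omega,\PP_\Omega^b)\le\lim_{n\to\infty}J(\PP_{\Sigma_n}^a,\PP_{\Sigma_n}^b)=2+4\int_\Omega G_\Omega(b,\cdot)\,d\nu_\Omega^b .\qedhere
\]
\end{proof}

\end{document}
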